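\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\bM}{\mathbf M}
\newcommand{\bu}{\mathbf u}
\newcommand{\bb}{\mathbf b}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fT}{\mathfrak T}
\newcommand{\se}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\orig}{\mathbf 0}
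\DeclareMathOperator{\tr}{tr}

\title{Passing through degenerate singularities in mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sun, Wang and Xue proved that a nondegenerate cylindrical singularity of mean curvature flow is isolated, and they determined the change of topology there. We remove the nondegeneracy hypothesis for neckpinches in all dimensions. Every neckpinch either is isolated or lies on a real analytic curve along which the flow vanishes at a single time. It follows that the flow of any closed mean convex surface in $\R^3$ has finitely many singular times, that its singular set consists of finitely many points and closed analytic curves, and that the flow of any embedded two-sphere has finitely many singular points. We also prove a corresponding dichotomy at degenerate singularities modeled by arbitrary cylinders. The proof extends the flow holomorphically along the spine and uses Hadamard's three circles theorem.
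\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The singularities that a mean curvature flow in $\R^{n+1}$ cannot be expected to avoid are modeled by round spheres and by the cylinders
\[
\cC_{n,k}=\mathbb S^{d}(\sqrt{2d})\times\R^k\subset\R^{d+1}_x\times\R^k_y,\qquad d=n-k,\quad 1\le k\le n-1 .
\]
When $k=1$ we speak of a \emph{neckpinch}. The cylinder alone does not determine how the flow continues. A dumbbell splits in two, the peanut of \cite{AAG} shrinks to a point, and the marriage ring collapses onto a circle, yet all three have the tangent flow $\cC_{2,1}$.

To distinguish such examples, one writes the rescaled flow $e^{\tau/2}\bM(-e^{-\tau})$ as a graph over $\cC_{n,k}$. By \cite{SX} and \cite[Theorem 1.4]{SWX2}, the graph function either decays exponentially in the Gaussian $L^2$ norm or, after a rotation, equals
\begin{equation}\label{eq:normal}
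\frac{\sqrt{2d}}{4\tau}\sum_{i\in\mathcal I}(y_i^2-2)+o(1/\tau),\qquad \emptyset\ne\mathcal I\subset\{1,\dots,k\}.
\end{equation}
Following \cite{SWX2}, the singularity is called \textbf{degenerate} in the first case. In the second case it is \textbf{nondegenerate} if $\mathcal I=\{1,\dots,k\}$, and \textbf{partially nondegenerate} otherwise. The last possibility does not occur for neckpinches.

Sun, Wang and Xue \cite[Theorem 1.1]{SWX1} proved that a nondegenerate singularity is isolated in spacetime and that the flow performs an $(n-k)$-surgery there. Our first theorem describes every neckpinch, with no further assumption. A \emph{mean curvature flow} means a unit-regular, cyclic mod $2$, integral Brakke flow of finite entropy. A \emph{box} is a set $Q=\overline{B^{d+1}_{r_1}}\times\overline{B^k_{r_\circ}}$.

\begin{theorem}\label{thm:neck}
Let $n\ge2$, and let $\bM$ be a mean curvature flow in $\R^{n+1}$ over $(-1,1)$ with a singularity modeled by $\cC_{n,1}$ at $(\orig,0)$. There are a box $Q$ and $t_\circ>0$ such that exactly one of the following holds in $Q\times[-t_\circ,t_\circ]$.
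\begin{enumerate}[label={\normalfont(\roman*)}]
\item {\rm(isolated point)} The only singularity is $(\orig,0)$. As $t$ crosses $0$, either a cylinder $\mathbb S^{n-1}\times[-1,1]$ becomes two disks, or a disk remains a disk, or a sphere disappears.
\item {\rm(analytic curve)} The singular set is a real analytic arc in the slice $\{t=0\}$ with $\orig$ in its interior. The flow is a smooth tube around this arc for $t<0$ and is empty for $t>0$.
\end{enumerate}
\end{theorem}

The degenerate case of Theorem \ref{thm:neck} comes from a result valid for all $k$. Near a cylindrical singularity the time slices are the level sets of a continuous \emph{arrival time} $\bu(x,y)$, by the mean convex neighborhood theorem \cite{CHH1,CHHW,BL}. For small $r_1$ put
\[
\fT(y)=\max_{|x|\le r_1}\bu(x,y).
\]
This is the time at which the cross-section over $y$ disappears. Its germ at $y=0$ does not depend on $r_1$.

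\begin{theorem}\label{thm:main}
Let $1\le k\le n-1$, and let $\bM$ have a degenerate singularity modeled by $\cC_{n,k}$ at $(\orig,0)$. Exactly one of the following holds.
\begin{enumerate}[label={\normalfont(\Alph*)}]
\item {\rm(infinite order)} $\fT\equiv0$ near $0$. There is a real analytic map $\gamma_\infty$ such that the singular set in some $Q\times[-t_\circ,t_\circ]$ is $\{(\gamma_\infty(y),y,0):|y|\le r_\circ\}$. Each of these points is modeled by a rotation of $\cC_{n,k}$. In $Q$, the flow is a smooth tube around the graph of $\gamma_\infty$ for $t<0$ and is empty for $t>0$.
\item {\rm(finite order)} There is a homogeneous polynomial $p\neq0$ on $\R^k$ of degree $m\ge3$ with
\[
\fT(y)=p(y)+o(|y|^m).
\]
If singular points $(x_\nu,y_\nu,t_\nu)\ne(\orig,0)$ converge to $(\orig,0)$, then $y_\nu\ne0$ for large $\nu$, $|x_\nu|+|t_\nu|^{1/2}=o(|y_\nu|)$, and $\nabla p(y_\nu/|y_\nu|)\to0$.
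\end{enumerate}
Suppose that {\rm(B)} holds and $\nabla p\ne0$ on $\R^k\setminus\{0\}$, which is automatic when $k=1$. Then there are a box $Q$ and $t_\circ>0$ with the following properties.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item {\rm(isolatedness)} The only singularity in $Q\times[-t_\circ,t_\circ]$ is $(\orig,0)$.
\item {\rm(convex cross-sections)} For $|t|\le t_\circ$ and $|y|\le r_\circ$, the cross-section of $\bM(t)\cap Q$ over $y$ is a smooth convex sphere if $t<\fT(y)$, a point if $t=\fT(y)$, and empty if $t>\fT(y)$.
\item {\rm(caps)} $\fT$ is smooth away from $0$, and $\nabla\fT=\nabla p+o(|y|^{m-1})$. At the point where the cross-section over $y\ne0$ disappears, the mean curvature is $(1+o(1))|\nabla p(y)|^{-1}$. As $y\to0$, the blow-ups at these points by the mean curvature subconverge to a bowl soliton times $\R^{k-1}$.
\item {\rm(topology change)} For $0<|t|\le t_\circ$, $\bM(t)\cap Q$ is homeomorphic to
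\[
\{(x,y):\ |x|^2=p(y)-t,\ |y|\le r_\circ\}.
\]
\end{enumerate}
\end{theorem}

For positive definite $p$, item (iv) is the surgery found in \cite{SWX1}. For $k=1$ and $p=cy^m$, item (iii) gives the curvature rate $|t|^{-1+1/m}$ of the rotationally symmetric examples of Angenent and Vel\'azquez \cite{AV}.

\subsection{Global implications}
White \cite[p.~533]{W2} conjectured that the singular set of a mean convex flow in $\R^3$ consists of isolated points and curves. Colding and Minicozzi \cite[Conjecture 1.6]{CM2} conjectured that the singular set of a closed flow with only spherical and cylindrical singularities has finitely many components. The next corollary proves the first statement. It proves the second in $\R^3$, and in any dimension when the cylindrical singularities are neckpinches.

\begin{corollary}\label{cor:global}
Let $\bM$ start from a smooth closed embedded hypersurface in $\R^{n+1}$ and have only spherical singularities and neckpinches. Then its singular set is a disjoint union of finitely many points and finitely many closed embedded real analytic curves. Each curve lies in one time slice, at which a whole component of the flow collapses onto it. In particular, there are finitely many singular times.

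This applies to all closed mean convex surfaces in $\R^3$, to all closed two-convex hypersurfaces in $\R^{n+1}$, and to all embedded two-spheres in $\R^3$. In the last case the singular set is finite.
\end{corollary}

Choi, Haslhofer and Hershkovits \cite{CHH2} showed that an ancient oval is a limit flow at a neckpinch if and only if spherical singularities accumulate there, and that otherwise all limit flows there are self-similar. Theorem \ref{thm:neck} excludes such accumulation. This rules out the ``sparkling bubbles'' discussed in \cite[\S1.1]{SWX1} at neckpinches.

\begin{corollary}
Every limit flow at a neckpinch is static, shrinking or translating.
\end{corollary}

For general $k$ we obtain the following regularity statement.

\begin{corollary}\label{cor:stratum}
The set of singularities modeled by rotations of $\cC_{n,k}$ is the union of a real analytic $k$-manifold, on which time is locally constant, and a set of parabolic Hausdorff dimension at most $k-1$.
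\end{corollary}

\subsection{Earlier work and what remains open}
Finiteness of the singular set for rotated graphs is due to Altschuler, Angenent and Giga \cite{AAG}. Without symmetry, Colding and Minicozzi \cite{CM2} placed the cylindrical singular set in Lipschitz submanifolds. Sun, Wang and Xue \cite{SWX2} placed its degenerate part in $C^{2,\alpha}$ submanifolds and found the leading asymptotics at degenerate points. Bamler and Lai \cite{BL} proved mean convexity and noncollapsing near every cylindrical singularity, so these two conclusions of \cite[Theorem 1.1]{SWX1} are already known without nondegeneracy.

Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved that the singular set is finite for \emph{generic} surfaces and generic mean convex hypersurfaces. Bamler, Schulze and Wang \cite{BSW} resolved the spacetime track into one with Morse singularities. Zeng \cite{Ze} proved finiteness of the number of components under additional hypotheses on the singular set. Our results concern the given flow, with no perturbation.

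The main difficulty is a question of unique continuation: can the singularity be flat to infinite order without a whole neighborhood of it in the spine being singular? Huang and Zhao \cite{HZ} proved unique continuation for global graphs over the cylinder and showed that it fails for local graphs. Tsiamis \cite{Ts} showed that in smooth metrics close to the Euclidean one any closed subset of the spine can be the singular set. Thus analyticity has to enter the proof.

We do not prove the conjecture of Colding and Minicozzi in full. For $k\ge2$ we do not treat partially nondegenerate singularities. When $p$ has nonzero critical points, we only confine the nearby singularities to a thin neighborhood of the cone $\{\nabla p=0\}$.

\subsection{Main idea of the proof}
We describe the cross-sections by their support function and extend it holomorphically in $y$. From it we read off a holomorphic function $T(y,t)$, the time at which the cross-section over $y$ would vanish if the flow were an exact cylinder. As long as $|T|\le\eps|t|$ on a complex domain much larger than $\sqrt{|t|}$, the flow stays holomorphic and $T$ changes very little. We follow the size $\rho(t)$ of a maximal such domain. If $\rho$ decays like a power of $|t|$, Taylor expansion produces the polynomial $p$. Otherwise we show that $\rho$ has a positive limit, which gives (A). The reason is that, by Hadamard's theorem, the rate at which the domain shrinks is almost nondecreasing. This plays the role of the almost monotonicity of the decay order in \cite{SWX1}.

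There is one obstacle. Hadamard's theorem needs balls, whereas a local solution of a parabolic equation stays holomorphic only on domains with corners on the real axis. This is familiar from the control theory of the heat equation \cite{MRR}. We therefore compare the flow with a discrete evolution that acts on arbitrary complex domains and differs from the flow by doubly exponentially small errors.

The holomorphic extension uses Angenent's parameter trick \cite{An}, localized as in \cite{EPS}. The identification of the caps through the classification of Du and Zhu \cite{DZ} follows \cite{SWX1}. Polynomial blow-up patterns like those in (B) go back to work on semilinear heat equations, see \cite{HV}.

\subsection{Organization of the paper}
Section \ref{S:pre} collects the results we quote and introduces the function $T$. Section \ref{S:hol} constructs the holomorphic extension and the discrete evolution. Section \ref{S:order} proves the dichotomy between finite and infinite order. Section \ref{S:geom} studies the flow near a singularity of finite order, and Section \ref{S:proof} completes the proofs. The equation for the support function is derived in the appendix.

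\section{Preliminaries}\label{S:pre}

\subsection{Mean convex neighborhoods and ancient flows}
Besides \eqref{eq:normal} and \cite[Theorem 1.1]{SWX1}, the local theory uses two results.

\begin{theorem}[{\cite[Theorem 1.11]{BL}}; for $k=1$ see \cite{CHH1,CHHW}]\label{thm:MCN}
Let $(\orig,0)$ be a cylindrical singularity of $\bM$. There is a continuous function $\bu$ on a neighborhood $\mathcal U$ of $\orig$ such that $\operatorname{spt}\bM(t)\cap\mathcal U=\{\bu=t\}$ for $t$ near $0$. At regular points $\bu$ is smooth and $\vec H=\nabla\bu/|\nabla\bu|^2$.
\end{theorem}

Let $U(|x|)$, $x\in\R^{d+1}$, be the function whose graph is the bowl soliton of unit speed. It is smooth in $x$ with positive definite Hessian, and $U'(s)/s\to1/d$ as $s\to\infty$. For $\bb\in\R^k\setminus\{0\}$ set
\begin{equation}\label{eq:bowl}
\bu_\bb(x,y)=\bb\cdot y-|\bb|^2\,U(|x|/|\bb|),\qquad \bu_0(x,y)=-|x|^2/2d .
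\end{equation}
These are the arrival times of a bowl times $\R^{k-1}$ and of the shrinking cylinder.

\begin{theorem}[\cite{BL,DZ}]\label{thm:ancient}
Let an ancient unit-regular integral Brakke flow have tangent flow $\cC_{n,k}$ at $-\infty$. Suppose that along some sequence $\tau\to-\infty$ the graph function of its rescaled flow is $o(1/|\tau|)$ on compact sets. Then its arrival time is a spacetime translate of some $\bu_\bb$, $\bb\in\R^k$.
\end{theorem}

Indeed, the flow is convex and noncollapsed by \cite[Theorem 1.2]{BL}. By \cite[Theorem 1.2]{DZ}, $|\tau|$ times the graph function converges to a quadratic polynomial, which must vanish here. By \cite[Theorem 1.10]{DZ}, the flow is then a cylinder or a bowl times $\R^{k-1}$.

\subsection{Support functions}
Let $S\subset\R^{d+1}$ be the unit sphere, with connection $\nabla$ and average $\langle\cdot\rangle$. Derivatives in $y$ are denoted by $D$ or by subscripts. We say that a hypersurface has \emph{convex cross-sections} if it is parametrized by $(\theta,y)\mapsto(h\theta+\nabla h,y)$ for a function $h(\theta,y)$ with $W=\nabla^2h+hg_S>0$. It is then transverse to the planes $\{y=\text{const}\}$, and $h(\cdot,y)$ is the support function of the cross-section over $y$. By Appendix \ref{S:app}, mean curvature flow reads
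\begin{equation}\label{eq:h}
\partial_th=-\tr W^{-1}+g^{ij}\big(h_{ij}-W^{-1}(\nabla h_i,\nabla h_j)\big),\qquad g_{ij}=\delta_{ij}+h_ih_j .
\end{equation}
For a small complex $(d+1)\times k$ matrix $P$, let $\se_P(\theta)=\big(1+(P^\top\theta)\cdot(P^\top\theta)\big)^{1/2}$. Dot products are complex bilinear, while $|\cdot|$ is the Hermitian norm. For constants $x_0,P,T$, the function
\begin{equation}\label{eq:model}
h=(x_0+Py)\cdot\theta+\sqrt{2d(T-t)}\;\se_P(\theta)
\end{equation}
solves \eqref{eq:h}. For real constants it describes the shrinking cylinder around the plane $x=x_0+Py$. The complex case follows by analytic continuation.

Fix $\alpha=1/2$, and let $X=C^{2,\alpha}(S;\C)$, with norm $\|\cdot\|$. Let $y\mapsto h(\cdot,y)\in X$ be holomorphic, or smooth in real $y$, and regard it as given at a time $t$. We define $\gamma,P,r,v,T$ by
\begin{equation}\label{eq:decomp}
\begin{gathered}
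\gamma=(d+1)\langle h\theta\rangle,\qquad P=D\gamma,\qquad r=\langle h\rangle/\langle\se_P\rangle,\\
h=\gamma\cdot\theta+r(\se_P+v),\qquad T=t+r^2/2d .
\end{gathered}
\end{equation}
These are holomorphic when $h$ is. Since $\se_P$ is even, $v$ has no spherical harmonics of degree $0$ or $1$.

\begin{definition}
A holomorphic map $h$ from an open subset of $\C^k$ to $X$ is \textbf{admissible at scale} $a>0$ if $\operatorname{Re}r>0$ and
\[
|P|\le2\eps,\qquad\|v\|\le2\eps,\qquad|T-(t+a)|\le2\eps a .
\]
\end{definition}

\subsection{Domains and constants}
We write $B_s$ for real balls and $\DD(z,s)$ for open balls in $\C^k$. For a small constant $\kappa>0$ let
\[
\Omega_\rho=\bigcup_{y\in B_\rho}\DD\big(y,\kappa(\rho-|y|)\big)\subset\C^k .
\]
This set is convex, its real points form $B_\rho$, and
\[
\DD(0,\kappa\rho)\subset\Omega_\rho\subset\DD(0,\rho),\qquad\Omega_\rho+\overline{\DD(0,\kappa s)}\subset\Omega_{\rho+s}.
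\]
In Section \ref{S:hol} we choose, in this order, small constants $q\le1/10$, $\eps_0$, $\kappa$, $\eps'$, $\eps$ and a large constant $L_*$. These, and the constants $c,C$ of that section, depend only on $n$ and the entropy. In later sections $c,C$ may also depend on the flow.

\section{Holomorphic extension along the spine}\label{S:hol}

\subsection{The equation near the cylinder}
Let $I=[-1,-q]$ and $R(t)=\sqrt{-2dt}$. For $B\subset\R^k$, let $\cY(B)$ and $\cZ(B)$ be the complex parabolic H\"older spaces $C^{2+\alpha,1+\alpha/2}$ and $C^{\alpha,\alpha/2}$ on $S\times B\times I$. We omit $B$ when $B=\R^k$. If $h=\gamma(y)\cdot\theta+R(t)+u$ with $\gamma$ independent of $t$, then \eqref{eq:h} becomes
\begin{equation}\label{eq:u}
\partial_tu-\cL u=\cN(D\gamma,D^2\gamma;J^2u),\qquad\cL=R^{-2}(\Delta_S+d)+\Delta_y .
\end{equation}
Here $J^2u$ is the spatial $2$-jet of $u$. The function $\cN$ is smooth in $(\theta,t)$ and holomorphic in its displayed arguments near zero. Both $\cN$ and its derivative in $J^2u$ vanish at zero.

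By Schauder theory the Cauchy problem for $\partial_t-\cL$ is solvable, with
\begin{equation}\label{eq:schauder}
\|u\|_\cY\le C\big(\|\partial_tu-\cL u\|_\cZ+\|u(\cdot,-1)\|_{C^{2,\alpha}}\big).
\end{equation}
Since $\cZ$ is a Banach algebra, the contraction mapping principle gives the following \emph{small data statement} for a suitable $\eps_0>0$. If $(D\gamma,D^2\gamma)$ is small enough in $C^\alpha$ and the initial value is small enough in $C^{2,\alpha}$, then \eqref{eq:u} has exactly one solution with $\|u\|_\cY\le\eps_0$. Its norm is at most $C$ times the size of these data, and it depends holomorphically on them. The same is true if we add a small source term in $\cZ$ and replace $\partial_y$ by $A(y)\partial_y$, where the complex matrix $A$ is close to the identity in $C^{1,\alpha}$. The solution is then holomorphic in $A$ as well.

For affine $\gamma$ with $D\gamma=P$ and initial value $u_0$, we denote the solution by $\cS(P,u_0)$.

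\begin{lemma}\label{lem:local}
Let $\gamma$ be affine with $|D\gamma|\le\eps_0$, and let $L\ge4$. Suppose that $u,\tilde u$ solve \eqref{eq:u} over $B_L$, have norm at most $\eps_0$ in $\cY(B_L)$, and agree at $t=-1$. If $\eps_0$ is small, then $\|u-\tilde u\|_{\cY(B_1)}\le Ce^{-cL}$.
\end{lemma}

\begin{proof}
The difference $w$ satisfies $\partial_tw-\cL w=f\cdot J^2w$ with $\|f\|_{\cZ(B_L)}\le C\eps_0$. Let $\zeta$ be a cutoff equal to $1$ on $B_{L-2}$ and supported in $B_{L-1}$. Put $\tilde w=\zeta e^{-c\sqrt{1+|y|^2}}w$. Then
\[
\|\partial_t\tilde w-\cL\tilde w\|_\cZ\le C(c+\eps_0)\|\tilde w\|_\cY+Ce^{-cL}.
\]
For small $c$ and $\eps_0$, the first term on the right is absorbed in \eqref{eq:schauder}.
\end{proof}

\subsection{A discrete evolution}
Let $h$ be admissible at time $-1$ and scale $1$ on an open set $V\subset\C^k$, and let $L\ge L_*$. Fix a cutoff $\chi$ on $\R^k$ equal to $1$ on $B_1$ and supported in $B_2$. For $z$ with $\DD(z,L^3/2)\subset V$, and for real $y$, set
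\begin{align*}
f_z(\theta)&=h(\theta,z)-\gamma(z)\cdot\theta-R(-1),\\
u_z(\theta,y)&=f_z(\theta)+\chi(y/L)\big[h(\theta,z+y)-h(\theta,z)-(P(z)y)\cdot\theta\big].
\end{align*}
The functions $P$ and $h-\gamma\cdot\theta$ are bounded on $V$. By Cauchy's estimates, their derivatives of order $l\ge1$ are $O(L^{-3l})$ on $\DD(z,2L)$. Hence
\begin{equation}\label{eq:uz}
\|f_z\|\le C\eps,\qquad\|u_z-f_z\|_{C^{2,\alpha}(S\times\R^k)}\le C/L .
\end{equation}
We may therefore define
\[
(\Phi h)(\theta,z)=\gamma(z)\cdot\theta+R(-q)+\cS(P(z),u_z)(\theta,0,-q).
\]
This is holomorphic in $z$. We regard it as given at time $-q$, and mark its quantities \eqref{eq:decomp} with primes.

\begin{lemma}\label{lem:step}
The constants can be chosen so that the following hold whenever $\DD(z,L^3)\subset V$.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item At $z$ we have $\operatorname{Re}r'>0$ and
\begin{equation}\label{eq:step}
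|P'-P|\le\frac CL,\qquad\|v'\|\le\frac12\|v\|+\frac CL,\qquad|T'-T|+|\gamma'-\gamma|\le C\Big(\|v\|+\frac1L\Big).
\end{equation}
\item If $\tilde h$ is also admissible on $\DD(z,L^3)$, then
\[
\sup_{\DD(z,1)}\|\Phi h-\Phi\tilde h\|\le C\sup_{\DD(z,L^3)}\|h-\tilde h\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\cS$ is bounded and holomorphic on a fixed ball. On a smaller ball it is therefore Lipschitz, and so is its derivative. Together with Cauchy's estimates this gives (b). It also shows that $\gamma'-\gamma$ is bounded on $\DD(z,L^3/2)$, so $|P'-P|\le CL^{-3}$ at $z$.

By \eqref{eq:uz}, replacing $u_z$ by $f_z$ changes $\Phi h(z)$ by $O(1/L)$. Write $f_z=(r\se_P-R(-1))+rv$. The solution with initial value $r\se_P-R(-1)$ is the one given by \eqref{eq:model}. The derivative of $\cS$ in $u_0$ is within $C\eps$ of the solution operator of $\partial_t-\cL$. That operator multiplies a spherical harmonic of degree $l$ by $q^{(l(l+d-1)-d)/2d}$. On functions in $X$ without harmonics of degree $0$ or $1$, its norm is thus at most $C_dq^{1/2+1/d}$, where $C_d$ depends only on $d$. Consequently
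\[
\Phi h(z)=\gamma\cdot\theta+\sqrt{2d(T+q)}\,\se_{P'}+w,\qquad\|w\|\le(C_dq^{1/2+1/d}+C\eps)\|v\|+C/L .
\]
For $\eps\ll q$ and large $L$, \eqref{eq:decomp} now gives
\[
|\gamma'-\gamma|+\big|r'-\sqrt{2d(T+q)}\big|\le C_d\|w\|,\qquad\|v'\|\le C_dq^{-1/2}\|w\|.
\]
We choose $q$ small in terms of $d$, and later $\eps$ small. This proves (a).
\end{proof}

By parabolic scaling, $\Phi$ acts on maps admissible at any time $t$ and scale $a$, and its output is given at time $t+(1-q)a$. The balls above then have radii $L^3\sqrt a$ and $\sqrt a$. In \eqref{eq:step}, $T'-T$ is divided by $a$ and $\gamma'-\gamma$ by $\sqrt a$.

\subsection{Extension of the flow}
Let $\bM$ have a singularity modeled by $\cC_{n,k}$ at $(\orig,0)$. Given $\Lambda\ge10L_*$, we work in $\mathcal Q=B^{d+1}_{2\Lambda}\times B^k_{2\Lambda}$ and ignore the flow outside it. After a large parabolic dilation, $\bM$ is as close as we wish to the shrinking cylinder on $\mathcal Q\times[-4,-1]$, and Theorem \ref{thm:MCN} holds on $\mathcal Q$ for $|t|\le4$. In particular $\bu<-1$ outside $\bM(-1)$.

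Suppose the cross-section over $y$ at a time $t\ge-1$ is a convex sphere. Its exterior is connected, so $\bu(\cdot,y)<t$ there. Thus
\begin{equation}\label{eq:nest}
\text{all later cross-sections over $y$ lie inside it.}
\end{equation}

\begin{definition}
Let $z\in\R^k$, $B_\rho(z)\subset B_\Lambda$, $-1\le t\le1$ and $0<a\le1$. We say that $\bM$ is a \textbf{tube} over $z+\Omega_\rho$ at time $t$ and scale $a$ if both of the following hold.
\begin{itemize}
\item Over $B_\rho(z)$ and during $[t-a,t]$, the flow is smooth of multiplicity one, with $|A|^2\le1/a$.
\item $\bM(t)$ has convex cross-sections over $B_\rho(z)$, and their support function extends to a map on $z+\Omega_\rho$ that is admissible at scale $a$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:ext}
Let $\bM$ be a tube over $z+\Omega_\rho$ at time $t$ and scale $a$. Let $L\ge L_*$, $\rho'=\rho-L^3\sqrt a/\kappa>0$ and $t'=t+(1-q)a$.
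\begin{enumerate}[label={\normalfont(\alph*)}]
\item Over $B_{\rho'}(z)$ and during $[t,t']$, the flow is smooth and close at scale $\sqrt a$ to a shrinking cylinder. It has convex cross-sections, which lie within $C\sqrt a$ of $\gamma(y,t)$.
\item $h(\cdot,t')$ extends holomorphically to the $\sqrt a$-neighborhood of $z+\Omega_{\rho'}$. There it differs from $\Phi(h(\cdot,t))$ by at most $C\sqrt a\,e^{-cL}$. In particular, the scaled form of \eqref{eq:step} holds for the flow itself on $z+\Omega_{\rho'}$.
\item If $h(\cdot,t')$ is admissible at a scale $a'\le\frac32qa$ on $\tilde z+\Omega_{\tilde\rho}\subset z+\Omega_{\rho'}$, then $\bM$ is a tube over this set at time $t'$ and scale $a'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Translate and scale so that $z=0$, $t=-1$ and $a=1$. Let $\gamma=\gamma(\cdot,-1)$.

\emph{Step 1: real $y$.} We use a standard form of pseudolocality. Given $\eps'>0$, there is $R'$ with the following property. Suppose a flow with our entropy bound is smooth with $|A|\le1$ in $B_{R'}\times[-2,-1]$, and at time $-1$ is a multiplicity one graph over $\cC_{n,k}$ in $B_{R'}$ with $C^1$ norm at most $1/R'$. Then it is smooth and $\eps'$-close in $C^5$ to the shrinking cylinder in $B_{10\sqrt n}\times I$. Indeed, a limit of counterexamples is a unit-regular flow which is smooth up to time $-1$ and equals $\cC_{n,k}$ at that time. It is therefore the shrinking cylinder, and the convergence is smooth by \cite{W4}.

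If $\eps$ is small and $L_*$ is large, this applies around $(\gamma(y),y)$ for every $|y|\le\rho-L+3$. By \eqref{eq:nest}, the flow has no other part over these points. This proves (a) and (c). It also shows that $u=h-\gamma\cdot\theta-R$ solves \eqref{eq:u} with $\|u\|_{\cY(B_{\rho-L+3})}\le C(\eps+\eps')$.

\emph{Step 2: complex $y$.} Let $\zeta$ be a cutoff equal to $1$ on $B_{\rho-L+1}$ and supported in $B_{\rho-L+2}$. Then $\tilde u=\zeta u$ satisfies
\begin{equation}\label{eq:cut}
\partial_t\tilde u-\cL\tilde u=\cN(\zeta D\gamma,\zeta D^2\gamma;J^2\tilde u)+F
\end{equation}
over all of $\R^k$, where $\|F\|_\cZ\le C(\eps+\eps')$ and $F=0$ over $B_{\rho-L+1}$. Let $\phi$ be a mollification of $\kappa(\rho-\frac32L-|y|)_+$ at unit scale. Then
\[
\kappa(\rho-2L-|y|)\le\phi(y)\le\kappa(\rho-L-|y|)_+,\qquad\|D\phi\|_{C^3}\le C\kappa .
\]
For $\lambda\in\C^k$ with $|\lambda|<1$, put $\Theta_\lambda(y)=y+\phi(y)\lambda$.

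For real $\lambda$, this is a diffeomorphism of $\R^k$ equal to the identity outside $B_{\rho-L}$. So $u_\lambda=\tilde u\circ\Theta_\lambda$ solves the equation obtained from \eqref{eq:cut} by replacing $\partial_y$ with $(D\Theta_\lambda)^{-\top}\partial_y$ and evaluating $\zeta D\gamma$ and $\zeta D^2\gamma$ at $\Theta_\lambda(y)$. The source $F$ is unchanged.

This Cauchy problem makes sense for complex $\lambda$. Indeed, for $|y|\le\rho-L$ we have $\zeta=1$ near $y$ and $\DD(\Theta_\lambda(y),1)\subset\Omega_\rho$, provided $\kappa L_*\ge1$. By Cauchy's estimates, the coefficients and the initial value are holomorphic in $\lambda$ with values in the relevant H\"older spaces. The data have size $C(\eps+\eps')$, and $(D\Theta_\lambda)^{-\top}$ is $C\kappa$-close to the identity. For small $\kappa$, $\eps'$ and $\eps$, the small data statement gives a solution of norm at most $C(\eps+\eps')$ which is holomorphic in $\lambda$. By uniqueness it equals $u_\lambda$ for real $\lambda$.

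Evaluating this solution at a fixed $y$ extends $u$ holomorphically to $\DD(y,\phi(y))$. Two balls with real centers that meet have an open set of real points in common, so these extensions agree on overlaps. Thus $u$ extends to a holomorphic map
\[
\Omega_{\rho-2L}\to C^{2+\alpha,1+\alpha/2}(S\times I)
\]
bounded by $C(\eps+\eps')$. By the identity theorem, the extension solves \eqref{eq:u} and has the given holomorphic initial value.

\emph{Step 3: comparison with $\Phi$.} Let $w$ be within distance $1$ of $\Omega_{\rho'}$. Then $\DD(w,L^3/2)\subset\Omega_{\rho-2L}$. For real $y\in B_L$ consider
\[
h(\theta,w+y,t)-\big(\gamma(w)+P(w)y\big)\cdot\theta-R(t).
\]
By Step 2 and Cauchy's estimates, its norm in $\cY(B_L)$ is at most $C(\eps+\eps'+1/L)\le\eps_0$. Over $B_L$ it solves the same equation as $\cS(P(w),u_w)$, with the same initial value. Lemma \ref{lem:local} gives the first estimate in (b). By Cauchy's estimate on unit balls, the quantities \eqref{eq:decomp} of $h(\cdot,-q)$ and of $\Phi h$ differ by $O(e^{-cL})$ on $\Omega_{\rho'}$. This gives the rest of (b).
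\end{proof}

\begin{lemma}\label{lem:start}
Let $\Lambda\ge10L_*$ and $0<\eps''<\eps$. After any sufficiently large dilation, $\bM$ is a tube over $\Omega_\Lambda$ at time $-1$ and scale $1$, with $|P|+\|v\|+|T|\le\eps''$.
\end{lemma}

\begin{proof}
Repeat Step 2 on the time interval $[-2,-1]$, with $\gamma=0$, $L=L_*$, $\rho=\Lambda+3L_*$ and $\Theta_\lambda(y,t)=y+(t+2)\phi(y)\lambda$. The initial value is now independent of $\lambda$, so no holomorphic data are needed. The equation acquires a linear first order term whose coefficients are bounded in terms of $\Lambda$. Solving on consecutive short time intervals shows that the linear operator remains invertible, with a bound depending on $\Lambda$. The data tend to zero as the dilation factor grows. So the contraction argument applies, and $h(\cdot,-1)-R(-1)$ extends to $\Omega_{\Lambda+L_*}$ with arbitrarily small norm.
\end{proof}

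\section{The order of a degenerate singularity}\label{S:order}

From now on the singularity at $(\orig,0)$ is degenerate. The rescaled flow converges to $\cC_{n,k}$ in $C^\infty_{\rm loc}$, and exponentially fast in $L^2$. By interpolation it converges exponentially fast in $C^4$ on compact sets. Hence, for some $\mu>0$,
\begin{equation}\label{eq:deg}
|D^lT(0,t)|\le C|t|^{1-l/2+\mu},\qquad l=0,1,2 .
\end{equation}
A large dilation makes the constant here as small as we like for $t\in[-1,0)$.

\subsection{The radius of the tube}
Fix $b\in(\frac13,\frac12)$ with $1-2b\le\mu$, and $\delta>0$ with $b+5\delta\le\frac12$ and $q^\delta\ge\frac34$. Next choose, in this order, a large integer $N$, large numbers $L_0$ and $\Lambda$, and a small $\eps''$. Dilate the flow so that Lemma \ref{lem:start} holds and the constant in \eqref{eq:deg} is at most $\eps''$. Put
\[
t_j=-q^j,\qquad L_j=L_0|t_j|^{-\delta},\qquad\ell_j=L_j^3|t_j|^{1/2}.
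\]
A subscript $j$ on $h,\gamma,P,v,T$ refers to time $t_j$.

We define radii recursively, starting from $\rho_0=\Lambda$. Suppose $\bM$ is a tube over $\Omega_{\rho_j}$ at time $t_j$ and scale $|t_j|$. Apply Proposition \ref{prop:ext} with $L=L_j$, so that $\rho_j'=\rho_j-\ell_j/\kappa$, and let
\[
\rho_{j+1}=\sup\big\{\rho\le\rho_j':\ |T_{j+1}|\le\eps|t_{j+1}|\text{ on }\Omega_\rho\big\}.
\]
Since $q^\delta\ge\frac34$, induction in \eqref{eq:step} gives $\|v_j\|\le4C/L_j$. Therefore, with $\eta_j=C_1/L_j$ for a fixed constant $C_1$, we have on $\Omega_{\rho_j'}$
\begin{equation}\label{eq:incr}
\|v_{j+1}\|+|P_{j+1}-P_j|+\frac{|\gamma_{j+1}-\gamma_j|}{|t_j|^{1/2}}+\frac{|T_{j+1}-T_j|}{|t_j|}\le\eta_j .
\end{equation}
We take $L_0$ so large that $\sum_j\eta_j\le\eps q^N/10$. Then $|P_j|$ and $\|v_j\|$ stay below $\eps$, and the recursion continues as long as the radii are positive.

Summing \eqref{eq:incr} gives the following principle. Let $\ell_j^*=\kappa^{-1}\sum_{i\ge j}\ell_i$, which is at most $C\ell_j$.
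\begin{enumerate}[label={\normalfont(P)}]
\item Let $j<j'$ and $2\ell_j^*\le\rho\le\rho_j$. Suppose $|T_j|+2\eta_j|t_j|\le\eps|t_{j'}|$ on $\Omega_\rho$. Then the recursion reaches $j'$, we have $\rho_{j'}\ge\rho/2$, and $|T_{j'}-T_j|\le2\eta_j|t_j|$ on $\Omega_{\rho/2}$.
\end{enumerate}

We write $f^{(l)}$ for the homogeneous part of degree $l$ of a holomorphic function $f$ at $0$. Recall that $\sup_{\DD(0,s)}|f^{(l)}|\le\sup_{\DD(0,s)}|f|$.

\begin{lemma}
The recursion never stops, and $\rho_j\ge c|t_j|^b$ for all $j$.
\end{lemma}

\begin{proof}
Since $\rho_j$ decreases, it suffices to show $\rho_j\ge\Lambda|t_j|^b$ when $N$ divides $j$. Assume this for $j$, and let $\rho=2\Lambda|t_{j+N}|^b$. We have $|T_j|\le\eps|t_j|$ on $\DD(0,\kappa\Lambda|t_j|^b)$. So on $\DD(0,\rho)$,
\[
\sum_{l\ge3}|T_j^{(l)}|\le2\eps|t_j|\big(2q^{bN}/\kappa\big)^3\le\tfrac13\eps|t_{j+N}|
\]
for large $N$, because $3b>1$. By \eqref{eq:deg}, on the same ball and for small $\eps''$,
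\[
\sum_{l\le2}|T_j^{(l)}|\le C\eps''\Lambda^2|t_j|^{1+\mu-(1-2b)}\le\tfrac13\eps|t_{j+N}|.
\]
Also $2\eta_j|t_j|\le\frac13\eps|t_{j+N}|$. Finally $\rho\ge2\ell_j^*$ for large $\Lambda$, because $b\le\frac12-3\delta$. Now (P) gives $\rho_{j+N}\ge\Lambda|t_{j+N}|^b$.
\end{proof}

We can thus define
\[
\beta=\limsup_{j\to\infty}\frac{\log\rho_j}{\log|t_j|}\in[0,b].
\]

\subsection{Finite order}

\begin{proposition}\label{prop:finite}
Suppose $\beta>0$. Then $\beta=1/m$ for an integer $m\ge3$. There are a real homogeneous polynomial $p\ne0$ of degree $m$ and $c_0>0$ such that $\rho_j\ge c_0|t_j|^{1/m}$ for large $j$, and
\[
|t_j|^{-1}|T_j-p|+|P_j|+\|v_j\|\to0\quad\text{uniformly on }\Omega_{c_0|t_j|^{1/m}} .
\]
\end{proposition}

\begin{proof}
Let $m=\lfloor1/\beta\rfloor$. We have $\rho_j\ge|t_j|^{\beta+o(1)}$. So on the unit ball, by \eqref{eq:incr},
\[
|T_j^{(l)}|\le|t_j|^{1-l\beta-o(1)},\qquad|T_{j+1}^{(l)}-T_j^{(l)}|\le|t_j|^{1+\delta-l\beta-o(1)} .
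\]
For $l\le m$ it follows that $T_j^{(l)}$ converges to a real polynomial $p_l$, with error at most $|t_j|^{1+\delta-l\beta-o(1)}$. Moreover $p_l=0$ if $l\beta<1$. Put $p=p_m$ and fix $0<\vartheta<\delta/(m+1)$. On $\DD(0,|t_j|^{\beta+\vartheta})$, the parts of degree greater than $m$ sum to at most $C|t_j|(|t_j|^{\beta+\vartheta}/\rho_j)^{m+1}$. Hence
\begin{equation}\label{eq:star}
|T_j-p|+2\eta_j|t_j|\le|t_j|^{1+(m+1)\vartheta-o(1)}\quad\text{on }\DD(0,|t_j|^{\beta+\vartheta}).
\end{equation}
Note also that $\ell_j^*\ll|t_j|^{\beta+\vartheta}\ll\rho_j$.

Suppose $p=0$. Since $(m+1)\beta>1$, we can pick $\vartheta'$ with $\vartheta/\beta<\vartheta'<(m+1)\vartheta$. Given a large $j'$, let $j$ be the largest integer with $|t_j|^{1+\vartheta'}\ge|t_{j'}|$. The right side of \eqref{eq:star} is $o(|t_{j'}|)$, so (P) gives
\[
\rho_{j'}\ge\tfrac12|t_j|^{\beta+\vartheta}\ge\tfrac12|t_{j'}|^{(\beta+\vartheta)/(1+\vartheta')} .
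\]
The last exponent is smaller than $\beta$, which contradicts the definition of $\beta$. So $p\ne0$ and $\beta=1/m$. Since $\beta<\frac12$, we have $m\ge3$.

Now choose $j$ in the same way with $\vartheta'=m\vartheta$. Let $\rho=2c_0|t_{j'}|^{1/m}$, where $c_0\le\frac12$ is so small that $|p|\le\frac12\eps|t_{j'}|$ on $\DD(0,\rho)$. Then $\rho\le|t_j|^{\beta+\vartheta}\le C\rho$. By \eqref{eq:star} and (P), we get $\rho_{j'}\ge\rho/2$ and $T_{j'}-p=o(|t_{j'}|)$ on $\Omega_{\rho/2}$. Finally, $P_j(0)\to0$, $P_j$ is bounded on $\DD(0,\kappa\rho_j)$, and $\rho/\rho_j\to0$. So $P_j=o(1)$ on $\DD(0,\rho)$. The statements about $P_{j'}$ and $v_{j'}$ now follow from \eqref{eq:incr}.
\end{proof}

\subsection{Infinite order}

\begin{proposition}\label{prop:flat}
If $\beta=0$, then $\rho_\infty:=\lim_j\rho_j>0$.
\end{proposition}

Assume $\beta=0$ for the rest of this section, so that $\log\rho_j=o(j)$. We write $\eps_i$ for a quantity $C|t_i|^\delta$. It is exponentially small in $i$.

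Fix a large $i$. We run the discrete evolution from time $t_i$ wherever it is defined. Put $\hat h_i=h_i$ and $V_i=\Omega_{\rho_i}$. For $j\ge i$ set
\begin{gather*}
G_j=\{z\in V_j:|\hat T_j(z)|<2\eps|t_j|\},\qquad V_{j+1}=\{z:\overline{\DD(z,\ell_j)}\subset G_j\},\\
\hat h_{j+1}=\Phi\hat h_j\quad\text{on }V_{j+1}.
\end{gather*}
Here $\Phi$ is taken at scale $|t_j|$ with $L=L_j$. As before, Lemma \ref{lem:step} shows by induction that $\hat h_j$ is admissible on $G_j$ and that \eqref{eq:incr} holds for the hatted quantities on $V_{j+1}$. The open sets $G_j$ decrease, and $G_i=\Omega_{\rho_i}$.

\begin{lemma}\label{lem:compare}
Let $i$ be large and $i\le j\le i^4$. Then $\Omega_{\rho_j}\subset G_j$. Conversely, if $\Omega_\rho\subset G_{j+1}$, then $\rho_j\ge(1-\eps_i)\rho$.
\end{lemma}

\begin{proof}
Suppose $\Omega_{\rho_j}\subset G_j$, and let $E_j=\sup_{\Omega_{\rho_j}}\|\hat h_j-h_j\|$, so that $E_i=0$. Then $\Omega_{\rho_j'}\subset V_{j+1}$. By Lemma \ref{lem:step}(b) and Proposition \ref{prop:ext}(b),
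\[
\|\hat h_{j+1}-h_{j+1}\|\le CE_j+Ce^{-cL_j}
\]
on the $|t_j|^{1/2}$-neighborhood of $\Omega_{\rho_j'}$. Inductively, this is at most $C^je^{-cL_i}$. Now $L_i\ge q^{-\delta i}$ and $j\le i^4$. So Cauchy's estimate gives, for large $i$,
\begin{equation}\label{eq:TT}
|\hat T_{j+1}-T_{j+1}|\le C^je^{-cL_i}\le\tfrac12\eps|t_{j+1}|\quad\text{on }\Omega_{\rho_j'} .
\end{equation}
Hence $\Omega_{\rho_{j+1}}\subset G_{j+1}$, which closes the induction.

Now suppose $\Omega_\rho\subset G_{j+1}$, so that $\rho\le\rho_i$. For $i<l\le j$ we have on $\Omega_\rho$
\[
|\hat T_l|\le2\eps|t_{j+1}|+2\eta_l|t_l|\le\tfrac12\eps|t_l| .
\]
By \eqref{eq:TT}, $\rho_l\ge\min\{\rho,\rho_{l-1}'\}$. Since $\rho_l'\ge(1-C|t_l|^\delta)\rho_l$, the claim follows.
\end{proof}

The next lemma is the almost monotonicity on which the argument rests.

\begin{lemma}\label{lem:three}
Let $i$ be large and $\DD(z,s)\subset G_i$. Let $s_j$ be the largest radius not exceeding $s$ with $\DD(z,s_j)\subset G_j$. Suppose $s_j\ge|t_j|^{1/10}$ for $i\le j\le i+J$. Then for $1\le J'\le J$,
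\[
\frac1{J'}\log\frac s{s_{i+J'}}\le(1+\eps_i)\Big(\frac1J\log\frac s{s_{i+J}}+\eps_i\Big).
\]
\end{lemma}

\begin{proof}
Let $\lambda_j=\log(s_j/s_{j+1})\ge0$. We claim that
\begin{equation}\label{eq:mono}
\lambda_{j+1}\ge(1-C|t_j|^\delta)\lambda_j-C|t_j|^\delta\qquad(i\le j\le i+J-2).
\end{equation}
Put $\tilde s=s_j-\ell_j$ and $\tilde\lambda=\log(\tilde s/s_{j+1})$. Since $\ell_j/s_j\le C|t_j|^\delta$, we have $\tilde\lambda\ge\lambda_j-C|t_j|^\delta$. So we may assume $\tilde\lambda>0$.

The function $\hat T_{j+1}$ is holomorphic on $\DD(z,\tilde s)$. Let $M(\sigma)$ be the supremum of its modulus on $\DD(z,\sigma)$. By \eqref{eq:incr} and the maximality of $s_{j+1}$,
\begin{gather*}
M(\tilde s)\le(2\eps+\eta_j)|t_j|,\qquad M(s_{j+1})=2\eps q|t_j|,\\
M(s_{j+2})\le(2\eps q+\eta_{j+1})q|t_j| .
\end{gather*}
In particular $s_{j+2}<s_{j+1}$. By Hadamard's theorem on the complex lines through $z$, $\log M$ is a convex function of $\log\sigma$. Comparing its slopes on $[s_{j+2},s_{j+1}]$ and $[s_{j+1},\tilde s]$ gives
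\[
\frac{\log(1/q)-C\eta_j}{\lambda_{j+1}}\le\frac{\log(1/q)+C\eta_j}{\tilde\lambda},
\]
which proves \eqref{eq:mono}.

Iterating, we get $\lambda_j\le(1+\eps_i)(\lambda_{j'}+\eps_i)$ whenever $i\le j\le j'<i+J$. If $J'<J$, the same inequality therefore holds between the average of the first $J'$ terms and the average of the remaining terms. The average of all $J$ terms is at least the smaller of these two averages. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
\emph{Step 1: there is $K\ge4$ with $\rho_{i^2}\ge\rho_i/K$ for all large $i$.} The function $\psi(j)=\log(\Lambda/\rho_j)$ is nonnegative, nondecreasing and $o(j)$. Put
\[
i_l=i^{2^l},\qquad A_l=\frac{\psi(i_{l+1})-\psi(i_l)}{i_{l+1}-i_l}.
\]
Then $A_l\to0$, and $A_l\le1$ for all $l$ if $i$ is large.

Start the discrete evolution at $i_l$. Apply Lemma \ref{lem:three} with $z=0$, $s=\kappa\rho_{i_l}$, $J=i_{l+2}-i_l$ and $J'=i_{l+1}+1-i_l$. By Lemma \ref{lem:compare}, $s_j\ge\kappa\rho_j\ge|t_j|^{1/10}$ for $i_l\le j\le i_{l+2}$. Hence
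\[
\frac1J\log\frac s{s_{i_l+J}}\le\frac{\psi(i_{l+2})-\psi(i_l)}{i_{l+2}-i_l}\le A_{l+1}+\frac2{i_{l+1}} .
\]
Since $\Omega_\sigma\subset\DD(0,\sigma)$, Lemma \ref{lem:compare} also gives $\rho_{i_{l+1}}\ge\frac12s_{i_l+J'}$. Therefore
\[
\psi(i_{l+1})-\psi(i_l)\le\log\frac2\kappa+J'(1+\eps_{i_l})\Big(A_{l+1}+\frac2{i_{l+1}}+\eps_{i_l}\Big).
\]
As $\eps_{i_l}\le1/i_{l+1}$, this yields $A_l\le A_{l+1}+C/i_{l+1}$. Summing over $l$ and using $A_l\to0$, we obtain $A_0\le C/i^2$. This is the claim.

\emph{Step 2: propagation to almost all of $\Omega_{\rho_i}$.} Start the discrete evolution at a large $i$, and let $\sigma=(\log i)^{-2}$. For real $z$ with $|z|\le(1-\sigma)\rho_i$, put $s(z)=\kappa(\rho_i-|z|)$. Then $\DD(z,s(z))\subset G_i$ and $s(z)/K\ge|t_i|^{1/10}$. For $J\le i^2$ and $\sigma\le\sigma'\le\frac12$, Lemma \ref{lem:three} gives
\begin{equation}\label{eq:chain}
\DD\big(z,s(z)/K\big)\subset G_{i+J}\ \Longrightarrow\ \DD\big(z,(1-\sigma')s(z)\big)\subset G_{i+J'},\qquad J'=\Big\lfloor\frac{\sigma'J}{4\log K}\Big\rfloor .
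\end{equation}
Indeed, if $J'\ge1$ then $\log(s/s_{i+J'})\le\sigma'/2+2i^2\eps_i\le\sigma'$.

By Step 1 and Lemma \ref{lem:compare}, the hypothesis of \eqref{eq:chain} holds at $z=0$ with $J=i^2-i$. If $|z'|\ge|z|$ and $|z'-z|\le s(z)/4$, then $\DD(z',s(z')/K)\subset\DD(z,s(z)/2)$. Moving radially, we reach any real $z$ with $|z|\le(1-\sigma)\rho_i$ in at most $C\log(1/\sigma)$ such moves. Each move uses \eqref{eq:chain} with $\sigma'=\frac12$ and divides $J$ by a constant. We finish with one use of \eqref{eq:chain} with $\sigma'=\sigma$. Since $c\sigma^Ci^2\ge i+1$ for large $i$, we obtain
\[
\DD\big(z,(1-\sigma)s(z)\big)\subset G_{2i+1}.
\]
These balls cover $\Omega_{(1-\sigma)\rho_i}$. By Lemma \ref{lem:compare},
\[
\rho_{2i}\ge(1-\eps_i)\big(1-(\log i)^{-2}\big)\rho_i .
\]
Along $i=2^l$ the losses are summable. Hence $\rho_\infty>0$.
\end{proof}

\section{Geometry of the flow near a singularity of finite order}\label{S:geom}

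In this section $\beta>0$, and $m$, $p$, $c_0$ are as in Proposition \ref{prop:finite}. We follow the cross-section over a point $z\ne0$ until it disappears.

\begin{proposition}\label{prop:blow}
Let $z_\nu\in\R^k\setminus\{0\}$ satisfy $z_\nu\to0$ and $z_\nu/|z_\nu|\to\hat y$. Put $g_\nu=|z_\nu|^{m-1}$ and $\bb=\nabla p(\hat y)$. For large $\nu$ there are points $x_\nu=o(|z_\nu|)$ and times $\sigma_\nu^*=p(z_\nu)+o(|z_\nu|^m)$ with the following properties.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item For $-1\le t\le\sigma_\nu^*$, the flow is smooth with convex cross-sections over a neighborhood of $z_\nu$. At time $\sigma^*_\nu$, the cross-section over $z_\nu$ lies in $B_{Cg_\nu}(x_\nu)$.
\item The parabolic blow-ups $g_\nu^{-1}\big(\bM-(x_\nu,z_\nu,\sigma_\nu^*)\big)$ subconverge to a flow whose arrival time is a spacetime translate of $\bu_\bb$.
\end{enumerate}
\end{proposition}

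\begin{proof}
We drop the index $\nu$ and write $s=|z|$. The symbol $o(1)$ refers to $\nu\to\infty$. Let $j$ be the largest integer with $\kappa c_0|t_j|^{1/m}\ge4s$. Then $|t_j|$ is comparable to $s^m$. By Proposition \ref{prop:finite} and Cauchy's estimate, on $\DD(z,s)$ we have
\[
T_j=p+o(s^m),\qquad DT_j=Dp+o(g),\qquad|P_j|+\|v_j\|=o(1).
\]
Fix $C_0$ with $|Dp|\le(C_0-2)g$ on $\DD(0,2s)$. Starting from $\sigma_0=t_j$, define
\begin{gather*}
a_l=T(z,\sigma_l)-\sigma_l,\qquad\sigma_{l+1}=\sigma_l+(1-q)a_l,\\
\varrho_l=c_1a_l/g,\qquad\tilde L_l=(\varrho_l/\sqrt{a_l})^{1/4}.
\end{gather*}
Here $a_0$ is comparable to $s^m$, and the constant $c_1$ is so small that $c_1C_0\le\eps$ and $\varrho_0\le s$. Since $m\ge3$, we have $a_0/g^2\to\infty$. Let $K_1$ be a large constant. We stop at the first index $l_*$ with $a_{l_*}<K_1^2g^2$.

We claim that for $l\le l_*$ the flow is a tube over $z+\Omega_{\varrho_l}$ at time $\sigma_l$ and scale $a_l$, and that on this set
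\begin{equation}\label{eq:run}
|P|+\|v\|+g^{-1}|DT-DT_j|\le o(1)+C/\tilde L_l .
\end{equation}
Here $C$ is independent of $l$ and $K_1$, and $o(1)$ is uniform in $l$. The right side will be at most $o(1)+CK_1^{-1/4}$, which is small for large $K_1$. Thus \eqref{eq:run} implies $|DT|\le C_0g$, and so $|T-T(z)|\le\eps a_l$ on $z+\Omega_{\varrho_l}$. That is, \eqref{eq:run} implies admissibility.

The claim holds for $l=0$. Assume it up to an index $l<l_*$, and apply Proposition \ref{prop:ext} with $L=\tilde L_l$. The loss of radius is $\varrho_l/(\kappa\tilde L_l)\le\varrho_l/2$. Let $\tilde\eta_l=\sup\|v(\cdot,\sigma_l)\|+1/\tilde L_l$. By \eqref{eq:step}, $a_{l+1}/a_l=q+O(\tilde\eta_l)$ lies in $[q/2,3q/2]$. So $\varrho_{l+1}\le\varrho_l/4$, and $1/\tilde L_l$ increases geometrically. The estimate for $v$ in \eqref{eq:step} then gives $\tilde\eta_l\le2^{-l}o(1)+C/\tilde L_l$, and the same bound at $l+1$. On $z+\Omega_{\varrho_{l+1}}$, this step changes $P$ by at most $C\tilde\eta_l$. By Cauchy's estimate, it changes $DT$ by at most $C\tilde\eta_la_l/\varrho_l\le C\tilde\eta_lg$. Summing over the steps gives \eqref{eq:run} at $l+1$, and the claim follows.

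Put $\sigma^*=\sigma_{l_*}$ and $x_\nu=\gamma(z,\sigma^*)$. Part (a) follows from Proposition \ref{prop:ext}(a). Summing \eqref{eq:step} from $l$ to $l_*$ gives
\begin{equation}\label{eq:drift}
\frac{|T(z,\sigma_l)-T(z,\sigma^*)|}{a_l}+\frac{|\gamma(z,\sigma_l)-x_\nu|}{\sqrt{a_l}}\le o(1)+\frac C{\tilde L_l} .
\end{equation}
For $l=0$ the right side is $o(1)$. Since $T(z,\sigma^*)-\sigma^*=O(g^2)=o(s^m)$, we get $\sigma^*=p(z)+o(s^m)$. Also $|\gamma_j(z)|\le|\gamma_j(0)|+o(s)=o(s)$, so $x_\nu=o(s)$.

Pass to a subsequential limit $\bM_\infty$ of the blow-ups. It is an ancient unit-regular integral Brakke flow. We may assume that $\hat a_i=\lim_\nu a_{l_*-i}/g^2$ exists for every $i\ge0$. These numbers tend to infinity, and their consecutive ratios are bounded. For fixed $i$ we have $\varrho_{l_*-i}=o(s)$, so $DT_j/g\to\bb$ on $z+\Omega_{\varrho_{l_*-i}}$. By \eqref{eq:run} and \eqref{eq:drift}, at a time $-\hat a_i+O(\hat a_i^{7/8})$ the flow $\bM_\infty$ has convex cross-sections over $\{|y|<c_1\hat a_i\}$, with
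\begin{equation}\label{eq:limit}
|P|+\|v\|+|DT-\bb|+\hat a_i^{-1/2}|\gamma(0)|+\hat a_i^{-1}|T(0)|\le C\hat a_i^{-1/8}.
\end{equation}
At these times, the rescaled flow of $\bM_\infty$ is therefore within $O(\hat a_i^{-1/8})$ of $\cC_{n,k}$ on compact sets.

Every tangent flow of $\bM_\infty$ at $-\infty$ is self-similar. Because the ratios $\hat a_{i+1}/\hat a_i$ are bounded, it agrees with the shrinking cylinder at some negative time. So it is the shrinking cylinder, and Theorem \ref{thm:ancient} applies. The arrival time of $\bM_\infty$ is thus a translate of some $\bu_{\bb'}$. If $\bb'=0$, then $DT=0$. If $\bb'\ne0$, then \eqref{eq:bowl} gives
\[
DT=\frac{r\,Dr}d=\frac{r/|\bb'|}{d\,U'(r/|\bb'|)}\,\bb'\longrightarrow\bb'\qquad\text{as }r\to\infty .
\]
In both cases \eqref{eq:limit} gives $\bb'=\bb$.
\end{proof}

\section{Proofs of the main theorems}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
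The statement is invariant under dilation, so we use the normalization of Section \ref{S:order}. The boxes below have $r_1=\Lambda$. The cross-sections over $y=0$ are smooth convex spheres for $t<0$ and shrink to $x=0$. So $\bu(x,0)<0$ for $x\ne0$, and $(\orig,0)$ is the only singular point over $y=0$. The alternatives (A) and (B) exclude each other by their assertions about $\fT$.

\emph{The case $\beta=0$.} By Proposition \ref{prop:flat} and \eqref{eq:incr}, $\gamma_j$ converges uniformly on $\Omega_{\rho_\infty}$ to a holomorphic map $\gamma_\infty$, which is real on $B_{\rho_\infty}$. Over $B_{\rho_\infty}$ the flow is smooth for $t<0$, and its cross-sections are convex spheres that shrink to $\gamma_\infty(y)$. By \eqref{eq:nest} and continuity, $\bu(x,y)\le0$, with equality exactly when $x=\gamma_\infty(y)$. So $\fT\equiv0$ there, and the flow is empty for $t>0$. Since $T_j\to0$, summing \eqref{eq:incr} gives
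\[
T_j=o(|t_j|),\qquad\gamma_j-\gamma_\infty=o(|t_j|^{1/2}),\qquad v_j\to0,\qquad P_j\to D\gamma_\infty .
\]
Hence each point $(\gamma_\infty(y),y,0)$ is a singularity modeled by the cylinder around the tangent plane of the graph of $\gamma_\infty$. This proves (A).

\emph{The case $\beta>0$.} Take a sequence $z_\nu$ as in Proposition \ref{prop:blow}, and pass to a subsequence along which the blow-ups converge. By \eqref{eq:nest}, the cross-sections over $z_\nu$ after time $\sigma_\nu^*$ lie in $B_{Cg_\nu}(x_\nu)$. The cross-section of the limit flow over $y=0$ is empty after a finite time. The supports converge, so for large $\nu$ and some constant $C'$, the continuous function $\bu(\cdot,z_\nu)$ omits the value $\sigma_\nu^*+C'g_\nu^2$. Therefore
\[
\fT(z_\nu)=\sigma_\nu^*+O(g_\nu^2)=p(z_\nu)+o(|z_\nu|^m).
\]
Since the sequence was arbitrary, $\fT=p+o(|y|^m)$. Moreover, any singular point $(x,z_\nu,t)$ with $t\ge-1$ satisfies $|x|=o(|z_\nu|)$ and $|t|=O(|z_\nu|^m)=o(|z_\nu|^2)$.

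Suppose $\bb=\nabla p(\hat y)\ne0$. Then the limit flow is smooth with multiplicity one, so the convergence is smooth by \cite{W4}. The limit has positive mean curvature and sweeps out $\R^{n+1}$. Hence the rescaled arrival times converge in $C^\infty_{\rm loc}$ to a translate of $\bu_\bb$. Together with Proposition \ref{prop:blow}(a), this shows that there is no singular point over $z_\nu$ for large $\nu$. This proves (B).

\emph{Items {\rm(i)--(iii)}.} Now assume $\nabla p\ne0$ away from $0$. Item (i) follows from (B). Every sequence $z_\nu$ as above has $\bb\ne0$. The function $\bu_\bb$ has negative definite Hessian in $x$, and $\nabla_y\bu_\bb\equiv\bb$. So for large $\nu$, $\bu(\cdot,z_\nu)$ has negative definite Hessian on the convex body bounded by the cross-section at time $\sigma_\nu^*$. The earlier cross-sections are convex spheres on which $\nabla_x\bu\ne0$.

Arguing by contradiction along sequences, we conclude the following for all small $y\ne0$. In $\{\bu\ge-1\}$, the function $\bu(\cdot,y)$ has a single critical point $\xi(y)$, which is a nondegenerate maximum. Its other level sets there are smooth convex spheres. This is (ii). By the implicit function theorem $\xi$ and $\fT$ are smooth for $y\ne0$, and
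\[
\nabla\fT(y)=\nabla_y\bu(\xi(y),y)=\nabla p(y)+o(|y|^{m-1}).
\]
At $(\xi(y),y)$ we have $H=1/|\nabla\bu|=1/|\nabla\fT(y)|$. Together with Proposition \ref{prop:blow}(b), this gives (iii).

\emph{Item {\rm(iv)}.} With $\xi(0)=0$, the unique maximizer $\xi$ is continuous. By (ii), the map
\[
(x,y)\mapsto\Big(\sqrt{\fT(y)-t}\;\frac{x-\xi(y)}{|x-\xi(y)|},\ y\Big),
\]
with first component $0$ when $x=\xi(y)$, is a continuous bijection from the compact set $\bM(t)\cap Q$ onto $\{|x|^2=\fT(y)-t,\ |y|\le r_\circ\}$. The latter set is $S\times\{\fT\ge t\}$ with the spheres over $\{\fT=t\}$ collapsed to points. So it suffices to find a diffeomorphism of $\overline{B_{r_\circ}}$ taking the pair $(\{\fT\ge t\},\{\fT=t\})$ to the corresponding pair for $p$.

Let $f_s=(1-s)p+s\fT$ for $s\in[0,1]$. Then $f_s=p+o(|y|^m)$ and $\nabla f_s=\nabla p+o(|y|^{m-1})$. For small $r_\circ$, $f_s$ has no critical point in $\overline{B_{r_\circ}}\setminus\{0\}$. Take $t_\circ\ll r_\circ^m$. At points of $\partial B_{r_\circ}$ where $|f_s|\le t_\circ$, the radial derivative $mp/r_\circ$ of $p$ is small compared with $|\nabla p|$. So the tangential gradient of $f_s$ is nonzero there. Thus for $0<|t|\le t_\circ$, the sets $\{f_s=t\}$ form a smooth family of compact hypersurfaces that avoid $0$ and are transverse to $\partial B_{r_\circ}$. The isotopy extension theorem gives the required diffeomorphism.
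\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neck}]
For $k=1$ the singularity is either nondegenerate or degenerate. In the first case, (i) holds by \cite[Theorem 1.1]{SWX1}, and a cylinder becomes two disks. In the second case we apply Theorem \ref{thm:main}. Alternative (A) gives (ii). In alternative (B) we have $p=cy^m$ with $c\ne0$, so items (i) and (iv) apply. A cylinder becomes two disks if $m$ is even and $c>0$. A disk remains a disk if $m$ is odd. A sphere disappears if $m$ is even and $c<0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
The singular set is compact. Spherical singularities are isolated, since near one the flow is a single convex component that vanishes there. By Theorem \ref{thm:neck}, every singular point thus has a neighborhood in which the singular set is either that point or an analytic arc through it in a time slice. A finite cover by such neighborhoods shows that there are finitely many isolated points. It also shows that the rest is a compact analytic $1$-manifold on which time is locally constant.

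Let $\Gamma$ be one of these closed curves. Shortly before its singular time, the flow near $\Gamma$ is a closed hypersurface. By Proposition \ref{prop:ext}(a), the nearest point projection makes it an $\mathbb S^{n-1}$-bundle over $\Gamma$. It is a component of the flow, and it collapses onto $\Gamma$.

Mean convex surfaces and two-convex hypersurfaces develop only spherical singularities and neckpinches \cite{W3,HK}. The same is true of embedded two-spheres in $\R^3$, by \cite{BK,Br}. In that case a singular curve would be preceded by a torus component. This is impossible, because the genus does not increase along the flow \cite{W1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stratum}]
The points that are not degenerate form a set of parabolic dimension at most $k-1$, by \cite[Theorem 1.1(i)]{SWX2}. Near a point of type (A), every singular point is cylindrical and the singular set is an analytic $k$-manifold in a time slice. The union of these local pieces is the manifold in the statement.

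Let $E$ be the set of points of type (B). At each of them, every parabolic blow-up of the singular set lies in $\{0\}\times\{\nabla p=0\}\times\{0\}$, which has dimension at most $k-1$. Suppose $\mathcal H^s(E)>0$ for some $s>k-1$. As in Federer's dimension reduction, the upper density of the Hausdorff content $\mathcal H^s_\infty$ of $E$ is positive at some point of $E$. Some blow-up at that point then has positive $\mathcal H^s_\infty$ content, which is a contradiction.
\end{proof}

\appendix
\section{The equation for the support function}\label{S:app}

Let $F(\theta,y)=(h\theta+\nabla h,y)$ and $\mathbf n=(\theta,-Dh)$. For $w\in T_\theta S$ and $w_i=\partial_{y_i}-W^{-1}\nabla h_i$ we compute
\begin{align*}
dF(w)&=(Ww,0),&d\mathbf n(w)&=(w,-\nabla_wDh),\\
dF(w_i)&=(h_i\theta,e_i),&d\mathbf n(w_i)&=\big(-W^{-1}\nabla h_i,\ -Dh_i+W^{-1}(\nabla h_i,\nabla Dh)\big).
\end{align*}
Thus $\mathbf n$ is an outward normal, and the vectors $dF(w)$ are orthogonal to the vectors $dF(w_i)$. In the first set of directions, the metric is $W^2$ and $\langle d\mathbf n,dF\rangle=W$. In the second, the metric is $g_{ij}=\delta_{ij}+h_ih_j$ and
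\[
\langle d\mathbf n(w_i),dF(w_j)\rangle=-h_{ij}+W^{-1}(\nabla h_i,\nabla h_j).
\]
Taking the trace gives
\[
|\mathbf n|H=\tr W^{-1}-g^{ij}\big(h_{ij}-W^{-1}(\nabla h_i,\nabla h_j)\big).
\]
Since $\langle\partial_tF,\mathbf n\rangle=\partial_th$, mean curvature flow is the equation $\partial_th=-|\mathbf n|H$. This is \eqref{eq:h}.

\begin{thebibliography}{CHHW}
\bibitem[AAG]{AAG} S. Altschuler, S. Angenent, Y. Giga, \emph{Mean curvature flow through singularities for surfaces of rotation}, J. Geom. Anal. 5 (1995).
\bibitem[An]{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
\bibitem[AV]{AV} S. Angenent, J. J. L. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).
\bibitem[BK]{BK} R. Bamler, B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
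\bibitem[BL]{BL} R. Bamler, Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.
\bibitem[BSW]{BSW} R. Bamler, F. Schulze, L. Wang, \emph{Morse resolution of mean curvature flows with cylindrical singularities}, arXiv:2609.18687.
\bibitem[Br]{Br} S. Brendle, \emph{Embedded self-similar shrinkers of genus $0$}, Ann. of Math. 183 (2016).
\bibitem[CHH1]{CHH1} K. Choi, R. Haslhofer, O. Hershkovits, \emph{Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness}, Acta Math. 228 (2022).
\bibitem[CHH2]{CHH2} K. Choi, R. Haslhofer, O. Hershkovits, \emph{A note on the selfsimilarity of limit flows}, Proc. Amer. Math. Soc. 149 (2021).
\bibitem[CHHW]{CHHW} K. Choi, R. Haslhofer, O. Hershkovits, B. White, \emph{Ancient asymptotically cylindrical flows and applications}, Invent. Math. 229 (2022).
\bibitem[CM]{CM2} T. H. Colding, W. P. Minicozzi II, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. 204 (2016).
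\bibitem[DHS]{DHS} J. M. Daniels-Holgate, O. Hershkovits, G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.
\bibitem[DZ]{DZ} W. Du, J. Zhu, \emph{Spectral quantization for ancient asymptotically cylindrical flows}, arXiv:2211.02595.
\bibitem[EPS]{EPS} J. Escher, J. Pr\"uss, G. Simonett, \emph{A new approach to the regularity of solutions for parabolic equations}, in Evolution Equations, Dekker, 2003.
\bibitem[HK]{HK} R. Haslhofer, B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017).
\bibitem[HV]{HV} M. A. Herrero, J. J. L. Vel\'azquez, \emph{Blow-up behaviour of one-dimensional semilinear parabolic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).
\bibitem[HZ]{HZ} Y. Huang, X. Zhao, \emph{On the rate of convergence of cylindrical singularity in mean curvature flow}, arXiv:2510.23499.
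\bibitem[MRR]{MRR} P. Martin, L. Rosier, P. Rouchon, \emph{On the reachable states for the boundary control of the heat equation}, Appl. Math. Res. Express (2016).
\bibitem[SWX1]{SWX1} A. Sun, Z. Wang, J. Xue, \emph{Passing through nondegenerate singularities in mean curvature flows}, arXiv:2501.16678.
\bibitem[SWX2]{SWX2} A. Sun, Z. Wang, J. Xue, \emph{Regularity of cylindrical singular sets of mean curvature flow}, arXiv:2509.01707.
\bibitem[SX]{SX} A. Sun, J. Xue, \emph{Generic mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy}, arXiv:2210.00419.
\bibitem[Ts]{Ts} R. Tsiamis, \emph{Mean curvature flows with prescribed singular sets}, arXiv:2604.14139.
\bibitem[W1]{W1} B. White, \emph{The topology of hypersurfaces moving by mean curvature}, Comm. Anal. Geom. 3 (1995).
\bibitem[W2]{W2} B. White, \emph{Evolution of curves and surfaces by mean curvature}, Proceedings of the ICM, Vol. I, Beijing, 2002.
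\bibitem[W3]{W3} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).
\bibitem[W4]{W4} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).
\bibitem[Ze]{Ze} L. Zeng, \emph{Finiteness of connected components of the singular set for mean curvature flow with cylindrical singularities}, arXiv:2612.10428.
\end{thebibliography}

\end{document}
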